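\documentclass[12pt,reqno]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{N-1}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\supp}{\operatorname{supp}}
\setlist{nosep,leftmargin=2.5em}
\title{\bf Classification of entire solutions of the Fisher--KPP equation without concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
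\maketitle

\begin{abstract}
We classify all $[0,1]$-valued entire solutions of $u_t=\Delta u+f(u)$ in $\R^N$ for every $C^{1,\alpha}$ monostable reaction with minimal speed $2\sqrt{f'(0)}$, and in particular for every KPP reaction of this regularity. An explicit trace at $t=-\infty$ maps the solutions other than $1$ homeomorphically onto the finite measures on the closed unit ball. It is an order isomorphism, and it turns space--time translations into multiplication by exponentials. The Hamel--Nadirashvili closure conjecture, recently proved by Guo, Wang and Zhou for concave $C^2$ reactions, follows without concavity. We also classify all nonplanar traveling waves and prove conjectures of Hamel and Rossi on transition fronts. The proof combines a sharp gradient bound, an almost conserved integral over backward cones, and the sliding method.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

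This paper is about entire solutions of the reaction--diffusion equation
\begin{equation}\label{eq:kpp}
 u_t=\Delta u+f(u),\qquad (t,x)\in\R\times\R^N,
\end{equation}
where $N\ge1$ and, for some $\alpha\in(0,1)$,
\begin{equation}\label{eq:f}
 f\in C^{1,\alpha}([0,1]),\qquad f(0)=f(1)=0,\qquad f>0\text{ on }(0,1),\qquad f'(0)=1.
\end{equation}
The model goes back to Fisher \cite{Fisher} and to Kolmogorov, Petrovskii and Piskunov \cite{KPP}. Any positive value of $f'(0)$ is reduced to $1$ by rescaling. We write $\cE$ for the set of classical solutions on $\R\times\R^N$ with values in $[0,1]$, with the topology of $C^{1,2}_\loc$. Our aim is to describe $\cE$ completely.

The simplest nonconstant elements of $\cE$ are the solutions of $u'=f(u)$ and the planar fronts $\phi_c(x\cdot\nu+ct)$, where $\nu\in\Sph$ and
\[
 \phi_c''-c\phi_c'+f(\phi_c)=0,\qquad \phi_c(-\infty)=0,\qquad \phi_c(+\infty)=1,\qquad \phi_c'>0 .
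\]
We use the following classical facts \cite{AW,HadelerRothe,Uchiyama}. There is $c_*\ge2$ such that $\phi_c$ exists exactly for $c\ge c_*$, and $\phi_c$ is unique up to translation. Our only assumption besides \eqref{eq:f} is that the minimal speed is the linear one:
\begin{equation}\label{eq:speed}
 c_*=2 .
\end{equation}
For $c>2$ write $c=\lambda+1/\lambda$ with $\lambda\in(0,1)$. After a translation, for some $\eta>0$,
\begin{equation}\label{eq:tail}
 \phi_c(s)=e^{\lambda s}\bigl(1+O(e^{\eta s})\bigr),\qquad \phi_c'(s)/\phi_c(s)\to\lambda\qquad\text{as }s\to-\infty .
\end{equation}
A translate of the critical profile $\phi:=\phi_2$ has one of two behaviors as $s\to-\infty$, which we label by an index $k=k(f)$:
\begin{equation}\label{eq:k}
 k=1:\ \ \phi(s)\sim|s|e^s;\qquad\qquad k=0:\ \ \phi(s),\ \phi'(s)=e^s\bigl(1+O(e^{\eta s})\bigr).
\end{equation}
The case $k=1$ is that of pulled fronts. The case $k=0$ is the borderline with pushed fronts, called pushmi-pullyu in \cite{AHR}. The KPP condition $f(u)\le u$ implies \eqref{eq:speed}. It also implies $k=1$, since $e^{-s}\phi(s)$ is then convex and positive and tends to $0$ at $+\infty$. For example, $f(u)=u(1-u)(1+au)$ with $a\ge0$ is concave, or KPP, only for $a\le1$. It satisfies \eqref{eq:speed} for $a\le2$, and $k=0$ when $a=2$ \cite{HadelerRothe}.

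\subsection*{The Hamel--Nadirashvili conjecture}

Let $v_1,\dots,v_n$ be planar fronts with distinct pairs $(\nu,c)$, one of which may be replaced by a spatially homogeneous solution. The solutions with data $\max_iv_i(-T,\cdot)$ at time $-T$ increase, as $T\to\infty$, to the least entire solution above all the $v_i$. We call it a \emph{finite HN solution}, after Hamel and Nadirashvili \cite{HN1999,HN2001}. For concave $f\in C^2$ they superposed fronts according to finite measures, with finitely many critical fronts allowed. They proved that their family contains every solution which tends to $0$ uniformly on $|x|\le c|t|$ as $t\to-\infty$ for some $c>2$, and they conjectured that it is dense in $\cE$. Constructions from measures supported away from the critical speed, without concavity, were given in \cite{Zlatos,TZZ,Alwan}.

Guo, Wang and Zhou \cite{GWZ} have proved the conjecture: for concave $f\in C^2$, the finite HN solutions are dense in $\cE$. They also attached a solution to every finite measure on the sphere of critical directions, and showed that these are exactly the purely critical solutions. Their theorem is an approximation theorem. The noncritical part of a general solution is obtained as an increasing limit, and the limits that occur are not identified. Concavity is the basis of their nonlinear dilation and superposition, and so of the whole proof.

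\subsection*{The classification theorem}

Let $B$ be the open unit ball of $\R^N$. Let $\cM$ be the set of finite nonnegative Borel measures on $\overline B$, with the weak topology. For $\xi\in\overline B$ and $m\in\cM$ put
\[
 \kappa(\xi)=1-|\xi|^2,\qquad e_\xi(t,x)=e^{\xi\cdot x+(1+|\xi|^2)t},\qquad H_m(t,x)=\int_{\overline B}e_\xi(t,x)\,dm(\xi).
\]
Each $H_m$ solves the linearized equation $H_t=\Delta H+H$. For $u\in\cE$ and $s>0$, define $m_s[u]\in\cM$ by
\begin{equation}\label{eq:ms}
 dm_s[u](\xi)=(s/\pi)^{N/2}\,\kappa(\xi)^k\,e^{s\kappa(\xi)}\,u(-s,2s\xi)\,d\xi,\qquad \xi\in B.
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:f} and \eqref{eq:speed}.
\begin{enumerate}[label=\rm(\roman*)]
\item For every $u\in\cE\setminus\{1\}$, the measures $m_s[u]$ converge in $\cM$ as $s\to\infty$. We call the limit $m[u]$ the \emph{trace} of $u$.
\item The trace is a homeomorphism of $\cE\setminus\{1\}$ onto $\cM$. Its inverse $m\mapsto u_m$ satisfies $u_m\to1$ as $m(\overline B)\to\infty$.
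\item $u_m\le u_{m'}$ if and only if $m\le m'$.
\item The translate $u_m(\cdot+t_0,\cdot+x_0)$ has trace $e_\xi(t_0,x_0)\,dm(\xi)$.
\end{enumerate}
\end{theorem}

Thus the translation flows on $\cE\setminus\{1\}$, for all these reactions, are conjugate to one linear flow. The solution is also given, to leading order, by a formula that holds uniformly wherever it is small. For $L>0$ set
\[
 K_L(\xi)=\frac{1-e^{-L\kappa(\xi)}}{\kappa(\xi)}\quad\text{if }k=1,\qquad\qquad K_L(\xi)=1+e^{-L\kappa(\xi)}\quad\text{if }k=0,
\]
where the first expression means $L$ on $\partial B$.

\begin{theorem}\label{thm:asym}
Assume \eqref{eq:f} and \eqref{eq:speed}. There are $L_1$ and $C$, depending only on $f$ and $N$, such that if $m\in\cM\setminus\{0\}$ and $L:=-\ln H_m(t,x)\ge L_1$, then
\[
 \left|\frac{u_m(t,x)}{\int_{\overline B}K_L(\xi)\,e_\xi(t,x)\,dm(\xi)}-1\right|\le C\,\frac{\ln L}{\sqrt L}.
\]
\end{theorem}

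\subsection*{The closure theorem and other consequences}

We assume \eqref{eq:f} and \eqref{eq:speed} from now on. The first consequence extends \cite[Theorem~1.1]{GWZ} to all such reactions.

\begin{corollary}\label{cor:closure}
The finite HN solutions are exactly the $u_m$ with $m\ne0$ finitely supported. They are dense in $\cE$, even if only fronts with speeds $c>2$ are used.
\end{corollary}

The next one classifies traveling waves and radial solutions, with no condition at infinity.

\begin{corollary}\label{cor:tw}
The solution $u_m$ has the form $V(x+ct\nu)$ if and only if $m$ is carried by $\{\xi\in\overline B:1+|\xi|^2=c\,\xi\cdot\nu\}$. It is radial in $x$ if and only if $m$ is invariant under orthogonal maps.
\end{corollary}

For $N=1$, a solution $u\in\cE$ is a \emph{transition front} \cite{BH} if, for some function $X$, the value $u(t,X(t)+x)$ tends to $0$ as $x\to-\infty$ and to $1$ as $x\to+\infty$, uniformly in $t$. Hamel and Rossi \cite[Section~1]{HR} proved the following statements, up to a reflection, for concave $f$ and solutions that are supercritical in the past. They conjectured them in general.

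\begin{corollary}\label{cor:HR}
Let $N=1$ and $m\ne0$. Put $u=u_m$, $\xi_-=\min\supp m$ and $\xi_+=\max\supp m$. Then $x^{-1}\ln u(0,x)\to\max\{\xi_-,0\}$ as $x\to-\infty$, and $u$ is a transition front if and only if $\xi_->0$. In that case $X$ can be chosen so that, as $t\to\pm\infty$,
\[
 -X(t)/t\to c_\pm:=\xi_\mp+1/\xi_\mp,\qquad u(t,X(t)+\cdot)\to\text{a translate of }\phi_{c_\pm}\ \text{ in }C^2(\R).
\]
In particular, a transition front with global mean speed $2$ is a translate of $\phi(x+2t)$.
\end{corollary}

\begin{remark}
The closure in the Hamel--Nadirashvili conjecture cannot be omitted, even for $N=1$ and $f(u)=u(1-u)$. Each solution of \cite{HN2001} lies below the sum of finitely many critical fronts and some $H_\mu$ with $\mu\in\cM$ (see \cite[Section~1]{HR} for $N=1$). Since \eqref{eq:ms} is linear and monotone in $u$, and $m_s[H_\mu]\to\kappa\mu$, its trace satisfies $\int_B\kappa^{-1}dm<\infty$. This fails when $m$ is Lebesgue measure on $B$.
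\end{remark}

\begin{remark}
Under \eqref{eq:f}, the assumption \eqref{eq:speed} is necessary for Theorem~\ref{thm:main}. If $c_*>2$, then $\phi_{c_*}$ decays at the larger characteristic rate \cite{AW}, so $\phi_{c_*}(s)\le Ce^s$. For $u=\phi_{c_*}(x\cdot\nu+c_*t)$ and either value of $k$, the mass of $m_s[u]$ is at most $Ce^{(2-c_*)s}$. Hence $u$ has the same trace as $0$. We do not classify entire solutions in this pushed case, and we do not know whether the closure statement holds there.
\end{remark}

\subsection*{Notations and organization}

We write $\cE^\circ=\cE\setminus\{0,1\}$ and $\cL=\partial_t-\Delta-1$. By the strong maximum principle, elements of $\cE^\circ$ take values in $(0,1)$. By parabolic estimates, $\cE$ is compact. The notation $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $f$ and $N$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. For $N=1$, the sphere carries the counting measure.

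Formula \eqref{eq:ms} is motivated by the Appell transform. If $\cL u=0$, then $(s/\pi)^{N/2}e^{s\kappa}u(-s,2s\xi)$ solves the heat equation in the variables $(1/4s,\xi)$. The nonlinearity should act as a Dirichlet condition on $\partial B$ when $k=1$ and as a Neumann condition when $k=0$. For the Dirichlet heat equation, initial traces weighted by the distance to the boundary, with a possible boundary part, are known \cite{HuiChou,HisaIshige}. The Dirichlet picture of a KPP front is that of \cite{Bramson,HNRR}. The weight $\kappa$ corresponds to the derivative martingale of branching Brownian motion \cite{LS}, and a similar functional appears in \cite{CCSZ}. None of these results is used in the proofs.

Section~\ref{sec:estimates} proves the inequalities $|\nabla\phi^{-1}(u)|\le1$ and $u_t\ge2|\nabla u|$ for all $u\in\cE^\circ$, together with a sliding principle. Section~\ref{sec:trace} uses them to construct the trace and to express small values of $u$ through it. In Section~\ref{sec:order} we show that the trace determines the order of solutions, and we construct solutions with traces supported in $B$. Section~\ref{sec:proofs} contains the proofs of the main results.

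\section{Differential estimates and a sliding principle}\label{sec:estimates}

For concave $f$, differential estimates for $\ln u$ are obtained in \cite[Theorem~2.1]{GWZ} from the sign of $f''$. Here we compare $u$ with the critical front instead, and obtain monotonicity by sliding.

\subsection{The gradient bound}

Put $q_c=\phi_c'\circ\phi_c^{-1}$ and $q=q_2$. Then $q_c$ is positive on $(0,1)$, vanishes at $0$ and $1$, and solves
\begin{equation}\label{eq:Q}
 QQ'=cQ-f .
\end{equation}
In particular $q(u)\le2u$. Let $Q$ be any positive solution of \eqref{eq:Q} on the range of a solution $u$. Set $\zeta=\int^u dv/Q(v)$ and $P=|\nabla\zeta|^2$. Substitution in \eqref{eq:kpp} and one differentiation give
\begin{gather}
 \zeta_t=\Delta\zeta+c+Q'(u)(P-1),\label{eq:zeta}\\
 P_t-\Delta P-2Q'(u)\nabla\zeta\cdot\nabla P\le2Q(u)Q''(u)\,P(P-1).\label{eq:P}
\end{gather}

The first lemma says that no entire solution is steeper than the critical front. In one dimension, steepness comparison goes back to \cite{KPP}; see \cite{AHR} for its quantitative use.

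\begin{lemma}\label{lem:grad}
\begin{enumerate}[label=\rm(\alph*)]
\item Every $u\in\cE$ satisfies $|\nabla u|\le q(u)$.
\item Let $c\ge2$, and let $\zeta_0$ be smooth, with bounded second derivatives and $|\nabla\zeta_0|\le1$. The solution of the Cauchy problem with datum $\phi_c(\zeta_0)$ satisfies $|\nabla u|\le q_c(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $c\in(0,2)$. For $\sigma>0$ solve \eqref{eq:Q} backward from $Q_\sigma(1)=\sigma$. The difference $Y=Q_\sigma-q$ satisfies $Y'=c-2+fY/(Q_\sigma q)$. At a largest zero of $Y$ in $(0,1)$ we would have $Y'<0$, which is impossible. Hence $Y>0$ and $Y'\ge c-2$. So $Q_\sigma$ exists on $(0,1]$ and
\begin{equation}\label{eq:Qbound}
 q<Q_\sigma\le q+\sigma+2-c .
\end{equation}
Since $Q_\sigma'\le c$, the limit $Q_\sigma(0)$ exists, and $Q_\sigma\ge\sigma-2$. If $Q_\sigma(0)=0$, then $w=Q_\sigma/u$ satisfies $0<w\le c$ and
\[
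 uw'=c-w-\frac{f(u)}{uw}\le c-2\sqrt{f(u)/u}.
\]
The right side is less than a negative constant near $0$, so $w\to\infty$ as $u\to0$, a contradiction. Thus $Q_\sigma$ is positive and $C^2$ on $[0,1]$. For $\sigma<\sigma'$, the difference $Q_{\sigma'}-Q_\sigma$ is positive and nondecreasing, hence at most $\sigma'-\sigma$.

As $\nabla u$ is bounded, $|\nabla u|\le Q_\sigma(u)$ for large $\sigma$. Suppose that the infimum $\sigma_*$ of such $\sigma$ is positive, and take $Q=Q_{\sigma_*}$. Then $\sup P=1$. A limit of translates of $u$ is an element of $\cE$ for which $P\le1$ and $P(0,0)=1$. By \eqref{eq:P} and the strong maximum principle, $P(0,\cdot)\equiv1$. Then $\zeta(0,\cdot)$ grows at unit rate along its gradient lines, although it is bounded. Therefore $\sigma_*=0$. Let $\sigma\to0$ and $c\to2$ in \eqref{eq:Qbound}.

(b) Replace $\zeta_0$ by $n\tanh(\zeta_0/n)$. On bounded time intervals the solution then stays in a compact subset of $(0,1)$. With $Q=q_c$, the inequality \eqref{eq:P} is a linear inequality for $P-1$ with bounded coefficients, so $P\le1$. Let $n\to\infty$.
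\end{proof}

For $u\in\cE^\circ$ we write $z=\phi^{-1}(u)$. Part (a) gives
\begin{equation}\label{eq:lip}
 |\nabla z|\le1,\qquad |\nabla\ln u|\le2 .
\end{equation}
Every nonzero solution of the Cauchy problem tends to $1$ uniformly on $|x|\le c't$ when $c'<2$ \cite{AW}. Apply this to the datum $\delta e^{-2|x|}$ and use \eqref{eq:lip}. For $\delta,\varepsilon\in(0,1)$ and $e\in\R^N$ with $|e|<2$, we obtain $M$ such that, for all $u\in\cE$,
\begin{equation}\label{eq:spread}
 u(t,x)\ge\delta\quad\Longrightarrow\quad u(t+\tau,x+\tau e)\ge1-\varepsilon\quad\text{for all }\tau\ge M .
\end{equation}

Where $u$ is small, it inherits an inequality from the linearized equation.

\begin{lemma}\label{lem:small}
For every $\varepsilon>0$ there is $\delta>0$ such that every $u\in\cE^\circ$ satisfies $\partial_t\ln u\ge1-\varepsilon+|\nabla\ln u|^2$ on $\{u\le\delta\}$.
\end{lemma}

\begin{proof}
Otherwise the inequality fails at $(0,0)$ for a sequence $u_n$ with $u_n(0,0)\to0$. The functions $w_n=u_n/u_n(0,0)$ are supersolutions of the heat equation. By \eqref{eq:lip},
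\[
 1\ge w_n(-s,0)\,\bigl(e^{s\Delta}e^{-2|\cdot|}\bigr)(0)\qquad\text{for }s\ge0,
\]
so they are locally bounded on $\{t\le0\}$. They solve $(w_n)_t=\Delta w_n+(f(u_n)/u_n)w_n$. By Schauder estimates, a subsequence converges in $C^{1,2}_\loc(\{t\le0\})$ to a positive solution of $\cL w=0$. The Li--Yau inequality \cite{LY} states that $\Delta\ln v\ge-N/(2\tau)$ for a positive solution $v$ of the heat equation that has existed for a time $\tau$. Applied to $e^{-t}w$, it gives $\Delta\ln w\ge0$. Thus $\partial_t\ln w\ge1+|\nabla\ln w|^2$, a contradiction.
\end{proof}

In particular, there are $\delta_0>0$ and, for each $|e|<2$, a number $\delta_e>0$ such that
\begin{equation}\label{eq:smallmono}
 \partial_t\ln u\ge\tfrac12\ \text{ on }\{u\le\delta_0\},\qquad u_t+e\cdot\nabla u>0\ \text{ on }\{u\le\delta_e\}.
\end{equation}
By \eqref{eq:spread}, each $u\in\cE^\circ$ has infimum $0$ and tends to $1$ as $t\to+\infty$. By \eqref{eq:smallmono}, $u(t,x)\to0$ as $t\to-\infty$ for one $x$, and then for every $x$ by \eqref{eq:lip}. Hence, for $0<\delta\le\delta_0$, there is a function $T\in C^1(\R^N)$ with
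\begin{equation}\label{eq:graph}
 \{u\le\delta\}=\{t\le T(x)\},\qquad |\nabla T|\le4 .
\end{equation}

\subsection{Sliding and monotonicity in cones}

The next lemma extends an ordering from the region where $u$ is small to the whole space. It follows the sliding method of \cite{BN,BH}. A weight is added so that no condition on $f$ near $1$ is needed.

\begin{lemma}\label{lem:slide}
Let $u,v\in\cE^\circ$ and $|e|<2$, and write $v^\tau(t,x)=v(t+\tau,x+\tau e)$. Suppose that, for some $\delta>0$, we have $u\le v^\tau$ on $\{u\le\delta\}$ for all $\tau\ge0$. Then $u\le v^\tau$ everywhere for all $\tau\ge0$.
\end{lemma}

\begin{proof}
We may assume $\delta\le\min\{\delta_0,\delta_e\}$. Let $T$ be as in \eqref{eq:graph}. Mollifying at a large scale gives $\widetilde T$ with $\widetilde T-T$ bounded, $|\nabla\widetilde T|\le4$ and $|\Delta\widetilde T|\le1/4$. For $\gamma=1/64$, the function $\Xi=e^{\gamma(t-\widetilde T(x))}$ satisfies $\Xi_t-\Delta\Xi\ge\gamma\Xi/2$. Since $f'(1)\le0$, there is $\varepsilon>0$ with $f'\le\gamma/4$ on $[1-\varepsilon,1]$. On the graph of $T$ we have $v^\tau\ge u=\delta$. By \eqref{eq:spread}, there is $M$ such that $u,v^\tau\ge1-\varepsilon$ on $\Omega=\{t>T(x)+M\}$ for all $\tau\ge0$. Let $\Sigma=\{0\le t-T(x)\le M\}$.

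\emph{Step 1: if $\tau\ge0$ and $u\le v^\tau$ on $\Sigma$, then $u\le v^\tau$ everywhere.} Only $\Omega$ has to be considered. The function $W=(u-v^\tau)_+/\Xi$ is bounded and vanishes outside $\Omega$. It is a subsolution of
\[
 W_t-\Delta W+2\gamma\nabla\widetilde T\cdot\nabla W+\tfrac\gamma4W=0
\]
on $\R\times\R^N$. Hence $\sup W(t,\cdot)\le e^{-\gamma(t-t')/4}\sup W$ for all $t'<t$, and $W=0$.

\emph{Step 2: sliding.} Any limit of translates of $u$ by points of $\Sigma$ equals $\delta$ somewhere on $[-M,0]\times\{0\}$, so it belongs to $\cE^\circ$. In particular $\sup_\Sigma u<1$. Also $v\ge\delta$ on $\Sigma$ by \eqref{eq:smallmono}, so $v^\tau\to1$ uniformly on $\Sigma$ as $\tau\to\infty$. By Step 1,
\[
 \tau_*=\inf\{\tau_1\ge0: u\le v^\tau\text{ for all }\tau\ge\tau_1\}
\]
is finite. Suppose $\tau_*>0$. Then $\inf_\Sigma(v^{\tau_*}-u)=0$, by Step 1 and the uniform continuity of $v$. Translating along a minimizing sequence gives $\tilde u\in\cE^\circ$ and $\tilde v\in\cE$ such that $\tilde u\le\tilde v^{\tau_*}$ with equality at $(0,0)$, and $\tilde u\le\tilde v$ on $\{\tilde u<\delta\}$. By the strong maximum principle, $\tilde u=\tilde v^{\tau_*}$ for $t\le0$. Choose $t\le0$ with $\tilde u(t,0)<\delta$. Then
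\[
 \tilde u(t,0)\le\tilde v(t,0)=\tilde u(t-\tau_*,-\tau_*e),
\]
which contradicts \eqref{eq:smallmono}. Thus $\tau_*=0$.
\end{proof}

By \eqref{eq:smallmono}, the lemma applies with $v=u$ and $\delta=\delta_e$. Hence $u_t+e\cdot\nabla u\ge0$ for all $|e|<2$, and we have proved the following.

\begin{proposition}\label{prop:cone}
Every $u\in\cE$ satisfies $u_t\ge2|\nabla u|$.
\end{proposition}

\section{The trace at $t=-\infty$}\label{sec:trace}

We integrate $u$ against approximate solutions of the adjoint linear equation on a backward cone. The two inequalities of Section~\ref{sec:estimates} show that the errors are integrable in time. This gives both the trace and the formula for small values of $u$.

\subsection{Estimates in a backward cone}

Fix $u\in\cE^\circ$ with $L:=-z(0,0)\ge L_0$, where $L_0$ is large and depends only on $f$ and $N$. Functions of space and time are evaluated at $(-s,y)$, $s>0$. We use the coordinates
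\[
 y=r\nu,\quad \nu\in\Sph,\qquad r=2s+b,\qquad R=2s+L,\qquad \ell=R-r=L-b .
\]
Thus $\ell$ is the depth of $y$ in the ball $B_R=\{|y|<R\}$. Regard $h=z-b$ as a function of $(s,b,\nu)$. By \eqref{eq:lip} and Proposition~\ref{prop:cone},
\begin{equation}\label{eq:h}
 \begin{aligned}
 \beta&:=-h_b=1-z_r\in[0,2],\\
 \theta&:=-h_s=z_t-2z_r\ge2(|\nabla z|-z_r)\ge|\nabla z|^2-z_r^2=r^{-2}|\nabla_\nu h|^2 .
 \end{aligned}
\end{equation}
So $h$ is nonincreasing in $s$ and in $b$. For $0\le b\le L$ this gives $h\le-L$, that is, $z\le-\ell$. For $b<0$, Proposition~\ref{prop:cone} and \eqref{eq:smallmono} give $u(-s,y)\le u(b/2,0)\le e^{b/4}u(0,0)$. Therefore $z\le0$ and $u\lesssim e^{-\ell/4}$ in $\overline{B_R}$.

Put $U=u$ if $k=1$ and $U=e^z$ if $k=0$. Let $a=\phi''/\phi'=2-f(\phi)/\phi'$. Equation \eqref{eq:zeta} reads
\begin{equation}\label{eq:z}
 z_t=\Delta z+2+a(z)(|\nabla z|^2-1).
\end{equation}
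If $k=1$, then $|\cL U|=|f(u)-u|\lesssim u^{1+\alpha}$. If $k=0$, then $\cL U=(1-a(z))(1-|\nabla z|^2)U$, where $1-|\nabla z|^2\le2\beta$ and $1-a(z)$ decays exponentially as $z\to-\infty$, by \eqref{eq:k}. In both cases, for a fixed small $\eta>0$, we have in $\overline{B_R}$
\begin{equation}\label{eq:U}
 U\asymp(1+|z|)^ke^z,\qquad |U-u|\lesssim e^{-\eta\ell}U,\qquad |\cL U|\lesssim e^{-\eta\ell}\beta^{1-k}U .
\end{equation}
We write $U_0=U(0,0)\asymp L^ke^{-L}$ and $D=2/\eta$.

Define
\[
 G(s,y)=(4\pi s)^{-N/2}e^{s-r^2/4s}=(4\pi s)^{-N/2}e^{-b-b^2/4s},\qquad \cA=\partial_s-\Delta+\frac ys\cdot\nabla .
\]
Then $(\partial_s-\Delta-1)(G\psi)=G\cA\psi$, and $G_r=-(1+L/2s)G$ on $\partial B_R$. Since $R'=2$, Green's formula gives, for smooth $\psi(s,y)$,
\begin{equation}\label{eq:green}
 \frac d{ds}\int_{B_R}GU\psi=\int_{B_R}G\,(U\cA\psi-\psi\cL U)+\int_{\partial B_R}G\Bigl[U\Bigl(\psi_r-\frac L{2s}\psi\Bigr)+\psi\,(U-U_r)\Bigr].
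\end{equation}
Our main test function is
\[
 \psi_*=1+(-1)^ke^{-w},\qquad w=\frac{L(R^2-r^2)}{2Rs}\in\Bigl[\frac{L\ell}{2s},\frac{L\ell}s\Bigr].
\]
Direct differentiation yields
\begin{equation}\label{eq:psi}
 \cA e^{-w}=\frac L{Rs}(w-N)e^{-w}\quad\text{in }B_R,\qquad (\psi_*)_r-\frac L{2s}\psi_*=-\frac{kL}s\quad\text{on }\partial B_R .
\end{equation}
Finally, set
\begin{gather*}
 I(s)=\int_{B_R}GU\psi_*,\qquad J(s)=\int_{B_R}GU,\\
 \rho(s,b)=\int_{|y|=2s+b}GU,\qquad A(s)=\int_{\Sph}e^{h(s,-\sqrt s,\nu)}d\nu .
\end{gather*}

The gradient bound prevents the mass $J$ from concentrating near $\partial B_R$.

\begin{lemma}\label{lem:layer}
For $s\ge L^{3/2}$,
\begin{enumerate}[label=\rm(\alph*)]
\item $J(s)\lesssim(1+\sqrt s/L)^kI(s)$;
\item $s^{(N-1+k)/2}A(s)\lesssim J(s)$;
\item $\rho(s,b)\lesssim s^{-1/2}(s^{-1/2}\ln s)^kJ(s)+s^{-2}e^{-L}$ for $L-D\ln s\le b\le L$.
\end{enumerate}
\end{lemma}

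\begin{proof}
For $-3\sqrt s\le b\le L$ we have $r\asymp s$, and so
\begin{equation}\label{eq:rho}
 \rho(s,b)\asymp s^{N/2-1}e^{-b^2/4s}\int_{\Sph}e^{-b}U\,d\nu .
\end{equation}
Let $-\sqrt s\le b\le L$ and $-3\sqrt s\le b'\le-2\sqrt s$. Along a ray, $z(b')\ge z(b)-(b-b')$ and $z(b)\le0$. As $U$ is an increasing function of $z$, \eqref{eq:U} gives
\[
 e^{-b'}U(b')\gtrsim\bigl(1+|z(b)|+b-b'\bigr)^ke^{h(b)} .
\]
The right side is at least a constant times $e^{-b}U(b)$, and at least $s^{k/2}e^{h(b)}$. Hence
\[
 \rho(s,b)\lesssim e^{-b^2/4s}\rho(s,b'),\qquad s^{N/2-1+k/2}A(s)\lesssim\rho(s,b').
\]
Integrating the second inequality in $b'$ proves (b). Integrating the first in $b$ and $b'$ bounds $J$ by a constant times the integral of $GU$ over $\{b\le-\sqrt s\}$. On that set $w\ge L/(2\sqrt s)$, so $\psi_*\gtrsim(1+\sqrt s/L)^{-k}$. This proves (a).

In (c) we have $b\ge-\sqrt s$ because $L_0$ is large, so $\int e^hd\nu\le A(s)$. Also $e^{-b}\le e^{-L}s^D$. Distinguish whether or not $|z|\le(D+N+3)\ln s$. This gives $U\lesssim(\ln s)^ke^z+s^{-D-N-2}$. Insert this in \eqref{eq:rho} and use (b).
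\end{proof}

\subsection{The flux in the borderline case}

When $k=0$, the last term of \eqref{eq:green} contains $U-U_r=\beta U$ and does not vanish. We bound it by $\theta$, which is a time derivative. This subsection is not needed for KPP reactions.

\begin{lemma}\label{lem:flux}
Let $k=0$, $S\ge L^{3/2}$ and $L-D\ln S\le b_0\le L$. Then
\[
 \int_S^{2S}\int_{|y|=2s+b_0}G\beta U\,ds\lesssim S^{-1/2}(\ln S)\,J(S)+S^{-1}e^{-L}.
\]
\end{lemma}

\begin{proof}
We first check that $a$ is bounded and $\sup a<2$. We have $a<2$, $a(-\infty)=1$ and $a'=-a^2+2a-f'(\phi)$. A sufficiently negative value of $a$ would lead to blow-up at a finite point. Near $+\infty$ we have $f'(\phi)\le1/2$. A value $a\ge1$ there would persist, and $\phi'$ would grow exponentially. So $a<1$ near $+\infty$, and the claim follows. Fix $\gamma\in(0,1)$ with $\gamma\le2-\sup a$.

Let $\omega(z)=e^{-2z}\phi'(z)^2$. Then $\omega'=2(a-1)\omega$, $\omega\asymp1$ on $(-\infty,0]$, and $\omega\lesssim\min\{1,e^{-2z}\}$. A subscript $0$ will denote the value at $(s,b_0,\nu)$. Put
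\[
 E=e^{\gamma h+(1-\gamma)h_0},\qquad W=\omega(z)E .
\]
In polar coordinates, \eqref{eq:z} becomes
\[
 \theta=-\beta_b+2(1-a)\beta+a\beta^2+\frac{a|\nabla_\nu h|^2+\Delta_\nu h}{r^2}+\frac{N-1}rz_r .
\]
Since $W_b/W=2(a-1)(1-\beta)-\gamma\beta$, it follows that
\[
 W\theta=-(W\beta)_b+(2-a-\gamma)W\beta^2+W\Bigl[\frac{a|\nabla_\nu h|^2+\Delta_\nu h}{r^2}+\frac{N-1}rz_r\Bigr].
\]
The term in $\beta^2$ is nonnegative. Integrate over $\Sph$ and over $b_0\le b\le b_1$, where $b_1=L+\gamma^{-1}(D+N+1)\ln S$.

At $b=b_0$ we have $W\asymp e^{h_0}$. At $b=b_1$, using $\omega e^{\gamma z}\lesssim1$ and $h_0\le-b_0$, we have $W\lesssim e^{-\gamma b_1-(1-\gamma)b_0}\le e^{-L}S^{-N-1}$. Integration by parts on the sphere and \eqref{eq:h} give, for $b\ge b_0$,
\[
 r^{-2}\Bigl|\int_{\Sph}W\Delta_\nu h\Bigr|\lesssim r^{-2}\int_{\Sph}W\bigl(|\nabla_\nu h|^2+|\nabla_\nu h_0|^2\bigr)\lesssim\int_{\Sph}E\,(\theta+\theta_0).
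\]
The term $ar^{-2}|\nabla_\nu h|^2$ is also bounded by $C\theta$, and $r\ge S$. Consequently, for $S\le s\le2S$,
\[
 \int_{\Sph}e^{h_0}\beta_0\,d\nu\lesssim e^{-L}S^{-N-1}+\int_{b_0}^{b_1}\!\int_{\Sph}E\,(\theta+\theta_0+S^{-1})\,d\nu\,db .
\]
Now $-E_s=E\,(\gamma\theta+(1-\gamma)\theta_0)\ge0$. Therefore
\[
 \int_S^{2S}E\,(\theta+\theta_0+S^{-1})\,ds\lesssim E|_{s=S}\le e^{h(S,-\sqrt S,\nu)},
\]
and so
\[
 \int_S^{2S}\!\int_{\Sph}e^{h_0}\beta_0\,d\nu\,ds\lesssim e^{-L}S^{-N}+(\ln S)A(S).
\]
The integral in the statement is at most $CS^{N/2-1}$ times the left side. Lemma~\ref{lem:layer}(b) finishes the proof.
\end{proof}

\subsection{Almost conserved integrals}

Call a smooth function $\psi$ \emph{admissible} if, for $s\ge L^{3/2}$,
\[
 |\cA\psi|\le\frac L{s^2},\quad |\psi|\le\min\Bigl\{1,\frac{L\ell}s\Bigr\}^k\quad\text{in }\overline{B_R},\qquad \Bigl|\psi_r-\frac L{2s}\psi\Bigr|\le\frac{L^k}s\quad\text{on }\partial B_R .
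\]
By \eqref{eq:psi}, a fixed multiple of $\psi_*$ is admissible.

\begin{lemma}\label{lem:dyadic}
If $\psi$ is admissible and $S\ge L^{3/2}$, then
\[
 \int_S^{2S}\Bigl|\frac d{ds}\int_{B_R}GU\psi\Bigr|\,ds\lesssim\Bigl(\frac LS+\frac1{\sqrt S}\Bigr)(\ln S)\Bigl(U_0+\sup_{[S,2S]}I\Bigr).
\]
\end{lemma}

\begin{proof}
We estimate the terms of \eqref{eq:green}, using \eqref{eq:U}. The term with $\cA\psi$, and the part of the term with $\cL U$ where $\ell\ge D\ln S$, are at most $CLs^{-2}J$.

If $k=1$, then $\psi=0$ on $\partial B_R$. By Lemma~\ref{lem:layer}(c), the remaining terms are at most
\[
 \frac Ls\rho(s,L)+\frac{CL}s\int_0^{D\ln S}\ell e^{-\eta\ell}\rho(s,L-\ell)\,d\ell\lesssim\frac{L\ln s}{s^2}J+\frac{Le^{-L}}{s^3}.
\]
If $k=0$, the first boundary term is at most $s^{-1}\rho(s,L)\lesssim s^{-3/2}J+s^{-3}e^{-L}$. The other terms are at most
\[
 \int_{\partial B_R}G\beta U+C\int_0^{D\ln S}e^{-\eta\ell}\int_{|y|=R-\ell}G\beta U\,d\ell,
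\]
and Lemma~\ref{lem:flux} bounds their integral in $s$. In both cases we conclude by Lemma~\ref{lem:layer}(a).
\end{proof}

For $\psi_*$ the estimate extends down to $s=0$.

\begin{proposition}\label{prop:I}
For all $s>0$, $|I(s)-U_0|\lesssim L^{-1/2}(\ln L)\,U_0$.
\end{proposition}

\begin{proof}
As $s\to0$, $G(s,\cdot)$ tends to the Dirac mass at $0$ and $\psi_*\to1$ near $0$. So $I(s)\to U_0$. For $s\le L^{3/2}$, split the integrals in \eqref{eq:green} at $\ell=L/2$.

Where $\ell\ge L/2$, we have $w\ge L^2/4s\ge\sqrt L/4$. Hence $\psi_*\ge1/2$, $|\cA\psi_*|\lesssim s^{-1}e^{-L^2/8s}$ and $|\cL U|\lesssim e^{-\eta L/2}U$. Where $0\le\ell\le L/2$, we have $b\ge L/2$ and $z\le b-L$. Hence $U\lesssim e^bU_0$ and $GU\lesssim s^{-N/2}e^{-L^2/16s}U_0$. It follows that
\[
 |I'|\lesssim\bigl(s^{-1}e^{-L^2/8s}+e^{-\eta L/2}\bigr)I+(1+L/s)R^Ns^{-N/2}e^{-L^2/16s}\,U_0 .
\]
The coefficients of $I$ and $U_0$ have integrals $O(L^{-1})$ over $(0,L^{3/2})$. Add the estimates of Lemma~\ref{lem:dyadic} for $S=S_j=2^jL^{3/2}$, $0\le j<n$. This gives
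\[
 \int_0^{S_n}|I'|\,ds\le CL^{-1/2}(\ln L)\Bigl(U_0+\sup_{(0,S_n]}I\Bigr),
\]
with $C$ independent of $n$. The supremum is finite. Since $L_0$ is large, it is therefore at most $2U_0$, and the claim follows.
\end{proof}

\subsection{Existence and continuity of the trace}

We now drop the restriction $-z(0,0)\ge L_0$.

\begin{proposition}\label{prop:trace}
For every $u\in\cE^\circ$ the limit $m[u]=\lim_{s\to\infty}m_s[u]$ exists in $\cM$, and
\begin{equation}\label{eq:cov}
 dm[u(\cdot+t_0,\cdot+x_0)](\xi)=e_\xi(t_0,x_0)\,dm[u](\xi).
\end{equation}
At each point where $L:=-z(t,x)\ge L_0$,
\begin{equation}\label{eq:asym}
 \int_{\overline B}K_L(\xi)\,e_\xi(t,x)\,dm[u](\xi)=\bigl(1+O(L^{-1/2}\ln L)\bigr)\,u(t,x),
\end{equation}
with a constant depending only on $f$ and $N$. With $m[0]=0$, the trace is continuous on $\cE\setminus\{1\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: convergence on the cone.} Assume first that $L=-z(0,0)\ge L_0$. Define $\tilde m_s\in\cM$ by
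\[
 \tilde m_s(\varphi)=\int_{B_R}GU\,(\kappa^k\varphi)(y/R)\,dy .
\]
For $\varphi\in C^2(\overline B)$, put $\Theta=\kappa^k\varphi$ and $\psi=\Theta(y/R)$. With $\xi=y/R$,
\[
 \cA\psi=\frac L{sR}\,\xi\cdot\nabla\Theta-R^{-2}\Delta\Theta,\qquad \kappa(\xi)\le\ell/s .
\]
So $\psi/(CL\|\varphi\|_{C^2})$ is admissible. By Lemma~\ref{lem:dyadic} and Proposition~\ref{prop:I}, $\tilde m_s(\varphi)$ has a limit $m(\varphi)$. Since $L^2U_0\lesssim1$,
\begin{equation}\label{eq:rate}
 |\tilde m_s(\varphi)-m(\varphi)|\lesssim\|\varphi\|_{C^2}\,s^{-1/2}\ln s\qquad\text{for }s\ge L^{3/2}.
\end{equation}
Taking $\varphi=1$ bounds the masses. Hence $m\in\cM$ and $\tilde m_s\to m$ weakly.

We have $\psi_*=(\kappa^kK_{LR/2s})(y/R)$, and $K_{LR/2s}\to K_L$ uniformly on $\overline B$ as $s\to\infty$. Thus $I(s)\to\int K_L\,dm$. By Proposition~\ref{prop:I} and \eqref{eq:U}, the measure $m$ satisfies \eqref{eq:asym} at $(0,0)$.

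\emph{Step 2: translates.} Fix $(t_0,x_0)$, and let $u'=u(\cdot+t_0,\cdot+x_0)$ and $s'=s+t_0$. In this step constants may depend on $L,t_0,x_0$ and $\varphi\in C^2(\overline B)$. A change of variables in \eqref{eq:ms} gives
\[
 m_{s'}[u'](\varphi)=\int_{|y-x_0|<2s'}G(s',y-x_0)\,u(-s,y)\,(\kappa^k\varphi)\Bigl(\frac{y-x_0}{2s'}\Bigr)dy .
\]
For $|y|\le3s$,
\[
 \frac{G(s',y-x_0)}{G(s,y)}=e_{y/R}(t_0,x_0)+O(s^{-1}),\qquad \frac{y-x_0}{2s'}=\frac yR+O(s^{-1}).
\]
Lemma~\ref{lem:layer} and Proposition~\ref{prop:I} give $J=O(\sqrt s)$, and $\rho(s,b)=O(s^{-1/2}\ln s)$ for $0\le\ell\le D\ln s$. The domain of integration differs from $B_R$ within a shell of bounded thickness around $\partial B_R$. By the bound on $\rho$ and \eqref{eq:lip}, the integral of $Gu$ over that shell tends to $0$. By \eqref{eq:U} and the same bounds, $\int_{B_R}G|U-u|\to0$. The errors $O(s^{-1})$ contribute $O(J/s)$. Therefore
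\[
 m_{s'}[u'](\varphi)\to\int_{\overline B}\varphi(\xi)\,e_\xi(t_0,x_0)\,dm(\xi).
\]
In particular $m=m[u]$. Every element of $\cE^\circ$ is a translate of one with $-z(0,0)\ge L_0$, and $e_\xi$ is multiplicative in $(t_0,x_0)$. This proves the existence of the trace, \eqref{eq:cov} and \eqref{eq:asym}.

\emph{Step 3: continuity.} Let $u_n\to u\in\cE^\circ$. By \eqref{eq:cov} we may assume $-z(0,0)>L_0$. For fixed $s$, the quantity $\tilde m_s(\varphi)$ depends continuously on the solution. So \eqref{eq:rate} gives $m[u_n]\to m[u]$. Continuity at $u=0$ follows from \eqref{eq:asym}, because $K_L\ge1/2$.
\end{proof}

For $k=1$ we have $K_L=\int_0^Le^{-\kappa\sigma}d\sigma$. In both cases, for $L\ge2$,
\begin{equation}\label{eq:K}
 \tfrac12\le K_L\le L,\qquad |\partial_L\ln K_L|\le1/L .
\end{equation}
Thus \eqref{eq:asym} shows that $m[u]\ne0$ for $u\in\cE^\circ$, and that
\begin{equation}\label{eq:HL}
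 \bigl|\ln H_{m[u]}(t,x)+L\bigr|\lesssim\ln L\qquad\text{when }L=-z(t,x)\ge L_0 .
\end{equation}

The total mass of the trace also controls the approach to the state $1$.

\begin{corollary}\label{cor:proper}
Let $u_n\in\cE^\circ$ and $H_n=H_{m[u_n]}$, and let $(t_n,x_n)$ be any points. Then $u_n(t_n,x_n)\to0$ if and only if $H_n(t_n,x_n)\to0$, and $u_n(t_n,x_n)\to1$ if and only if $H_n(t_n,x_n)\to\infty$.
\end{corollary}

\begin{proof}
By \eqref{eq:cov}, assume $(t_n,x_n)=(0,0)$. Define $\tau_n$ by $u_n(\tau_n,0)=\phi(-L_0)$. By \eqref{eq:HL}, $H_n(\tau_n,0)\asymp1$, and $1\le\partial_t\ln H_n\le2$. If $\tau_n\to+\infty$, then $H_n(0,0)\to0$, and $u_n(0,0)\to0$ by \eqref{eq:smallmono}. If $\tau_n\to-\infty$, then $H_n(0,0)\to\infty$, and $u_n(0,0)\to1$ by \eqref{eq:spread}. If $\tau_n$ is bounded, then so is $\ln H_n(0,0)$. In that case all limit points of $u_n$ lie in $\cE^\circ$, so $u_n(0,0)$ stays away from $0$ and $1$. Every subsequence has a further subsequence of one of these three kinds.
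\end{proof}

\section{Comparison and construction of entire solutions}\label{sec:order}

We show that the trace determines the solution, and that every measure with compact support in $B$ is a trace.

\subsection{The trace determines the order}

The uniformity of \eqref{eq:asym} supplies the hypothesis of the sliding lemma.

\begin{proposition}\label{prop:order}
If $u,v\in\cE\setminus\{1\}$ and $m[u]\le m[v]$, then $u\le v$.
\end{proposition}

\begin{proof}
We may assume $u\ne0$. Then $m[v]\ne0$, so $u,v\in\cE^\circ$. Fix $\tau>0$ and let $w=v(\cdot+\tau,\cdot)$. By \eqref{eq:cov}, $m[w]\ge e^\tau m[u]$. We claim that $u\le w$ on $\{u\le\delta\}$ for some $\delta>0$.

If not, there are points $p_n$ with $w(p_n)<u(p_n)\to0$. Write $u(p_n)=\phi(-L_n)$ and $w(p_n)=\phi(-L_n')$, so that $L_n'>L_n\to\infty$. Since $H_{m[w]}\ge H_{m[u]}$, \eqref{eq:HL} gives $L_n'\le L_n+C\ln L_n'$. Hence $L_n'/L_n\to1$. By \eqref{eq:K}, $K_{L_n'}/K_{L_n}\to1$ uniformly on $\overline B$. Now \eqref{eq:asym} gives $w(p_n)\ge(e^\tau-o(1))u(p_n)$, a contradiction.

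Since $w_t\ge0$, Lemma~\ref{lem:slide} applies with $e=0$ and yields $u\le w$ everywhere. Let $\tau\to0$.
\end{proof}

\subsection{Measures supported inside the ball}

The lower barrier and the decay estimate for $H^p$ in the next proof are taken from \cite[Section~3.1]{GWZ}. Without the KPP condition, $H$ is not a supersolution of \eqref{eq:kpp}. We obtain the upper bound from Lemma~\ref{lem:grad}(b) instead.

\begin{proposition}\label{prop:exist}
If $\mu\in\cM\setminus\{0\}$ has compact support in $B$, then $\kappa^k\mu$ is the trace of some $u\in\cE^\circ$.
\end{proposition}

\begin{proof}
Choose $0<\lambda<\lambda_1<1$ with $\supp\mu\subset\{|\xi|\le\lambda\}$. Put $H=H_\mu$, $c=\lambda+1/\lambda$ and $g(H)=\phi_c(\lambda^{-1}\ln H)$. By \eqref{eq:tail}, we can fix $p\in(1,1+\alpha]$ such that $p\lambda_1^2<1$ and $|g(H)-H|\le CH^p$ for all $H>0$. Constants in this proof may depend on $\lambda,\lambda_1,p$. Since $|\nabla H|\le\lambda H$,
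\begin{equation}\label{eq:Hp}
 \cL H^p\ge c_0H^p,\qquad c_0=(p-1)(1-p\lambda_1^2)>0 .
\end{equation}
Let $u_n$ solve \eqref{eq:kpp} for $t>-n$, with $u_n(-n,\cdot)=g(H(-n,\cdot))$. Put $F(v)=(v-\Lambda v^p)_+$, where $\Lambda$ is a large constant.

\emph{Step 1: the lower bound.} Where $F(H)>0$, we have $H<1$ and
\[
 \cL F(H)\le-\Lambda c_0H^p\le f(F(H))-F(H).
\]
So $F(H)$ is a subsolution of \eqref{eq:kpp}. It lies below $g(H)$, and hence $u_n\ge H-\Lambda H^p$.

\emph{Step 2: the upper bound.} Lemma~\ref{lem:grad}(b) gives $|\nabla u_n|\le q_c(u_n)$. Where $F(u_n)>0$, the value $u_n$ is small, so $|\nabla u_n|\le\lambda_1u_n$ by \eqref{eq:tail}. Also $|F'(u_n)|\le1$ there. On this set,
\[
 \cL F(u_n)=F'(u_n)f(u_n)-F(u_n)-F''(u_n)|\nabla u_n|^2\le(C-\Lambda c_0)u_n^p\le0 .
\]
Thus $F(u_n)$ is a bounded subsolution of the linear equation. Moreover $F(g(H))\le H$ for large $\Lambda$. Indeed, if $v=g(H)$ is small, then $H\le2v$ and $v-H\le C2^pv^p$. By comparison, $F(u_n)\le H$ for all $t\ge-n$.

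The function $F$ attains its maximum at $v_*=(p\Lambda)^{-1/(p-1)}$, and $F(v)\ge(1-1/p)v$ on $[0,v_*]$. Suppose $H(t,x)<F(v_*)$. As $H_t>0$, we have $H<F(v_*)$, and so $u_n\ne v_*$, on the whole segment $[-n,t]\times\{x\}$. At its initial point $u_n=g(H)<v_*$, because $F(v_*)\le g^{-1}(v_*)$. Therefore $u_n(t,x)<v_*$. At this point $(1-1/p)u_n\le H$, and $u_n\le H+\Lambda u_n^p\le H+CH^p$. If instead $H(t,x)\ge F(v_*)$, then $u_n\le1\le CH^p$.

\emph{Step 3: the trace.} A subsequence of $u_n$ converges to some $u\in\cE$ with $|u-H|\le CH^p$. In particular $u\in\cE^\circ$. By \eqref{eq:Hp}, $e^{-(1+c_0)t}H^p$ is a positive supersolution of the heat equation, so
\[
 \int_{\R^N}G(s,y)H(-s,y)^p\,dy\le e^{-c_0s}H(0,0)^p\to0 .
\]
Hence $m_s[u]-m_s[H]\to0$. The function $G(s,y)e_\xi(-s,y)$ is the Gaussian density in $y$ with mean $2s\xi$ and covariance $2s\,\mathrm{Id}$. It follows that $m_s[H]\to\kappa^k\mu$.
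\end{proof}

\section{The classification and closure theorems}\label{sec:proofs}

It remains to pass to general measures by compactness, and to read off the consequences.

\subsection{Proof of the classification theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (i) and (iv), and the continuity of the trace, are in Proposition~\ref{prop:trace}. By \eqref{eq:ms}, $u\le v$ implies $m[u]\le m[v]$. Proposition~\ref{prop:order} gives the converse. This proves (iii) and the injectivity of the trace.

Suppose $u_n\in\cE\setminus\{1\}$ and $m[u_n]\to m$. The masses $H_{m[u_n]}(0,0)$ are bounded. By Corollary~\ref{cor:proper}, no limit point of $u_n$ in the compact space $\cE$ equals $1$. Every limit point therefore has trace $m$. By injectivity, $u_n$ converges to the unique solution with trace $m$. So the range of the trace is closed and its inverse is continuous.

By Proposition~\ref{prop:exist}, the range contains all measures with compact support in $B$. These are dense in $\cM$, so the trace is onto. Finally, if $m(\overline B)\to\infty$, then $u_m(0,0)\to1$ by Corollary~\ref{cor:proper}. Hence $u_m\to1$ by compactness and the strong maximum principle.
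\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Let $L'=-\phi^{-1}(u_m(t,x))$. By Corollary~\ref{cor:proper}, $L'\to\infty$ as $L\to\infty$, uniformly in $m,t,x$. For large $L$, \eqref{eq:HL} gives $|L'-L|\lesssim\ln L$. Then \eqref{eq:K} gives $K_{L'}/K_L=1+O(L^{-1}\ln L)$. Apply \eqref{eq:asym} with $L'$.
\end{proof}

\subsection{Proof of the closure theorem and the other corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:closure}]
Let $a>0$ and $\xi\in\overline B$. By Theorem~\ref{thm:main}(iv) and injectivity, $u_{a\delta_\xi}$ depends only on $\xi\cdot x+(1+|\xi|^2)t$. It increases from $0$ to $1$ in time. So it is homogeneous if $\xi=0$, and otherwise it is a planar front with direction $\xi/|\xi|$ and speed $|\xi|+1/|\xi|$. As $a$ varies we obtain all its translates.

Let $\xi_1,\dots,\xi_n$ be distinct. A measure dominates each $a_i\delta_{\xi_i}$ exactly when it dominates their sum $m$. By Theorem~\ref{thm:main}(iii), $u_m$ is the least entire solution above all the $u_{a_i\delta_{\xi_i}}$. This is the corresponding finite HN solution. Nonzero measures with finite support in $B\setminus\{0\}$ are dense in $\cM$, and their masses are unbounded. Theorem~\ref{thm:main}(ii) now gives density in $\cE$.
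\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tw}]
The solution $u_m$ has the form $V(x+ct\nu)$ exactly when it is invariant under all translations $(\tau,-c\tau\nu)$. By Theorem~\ref{thm:main}, this means that $e_\xi(\tau,-c\tau\nu)=1$ on $\supp m$ for all $\tau$. The second statement holds because \eqref{eq:ms} commutes with orthogonal maps and the trace is injective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HR}]
Write $H=H_m$. As $x\to-\infty$, $x^{-1}\ln H(0,x)\to\xi_-$. If $H(0,x)\to0$, then $\ln u(0,x)\sim\ln H(0,x)$ by Theorem~\ref{thm:asym} and \eqref{eq:K}. Otherwise $\xi_-\le0$, and $H(0,x)$ stays bounded away from $0$. Then so does $u(0,x)$, by Corollary~\ref{cor:proper}. This proves the first statement.

By Corollary~\ref{cor:proper}, $u$ is a transition front if and only if $H(t,X(t)+x)$ tends to $0$ and $\infty$ as $x\to-\infty$ and $x\to+\infty$, uniformly in $t$. If $\xi_->0$, this holds with $X$ defined by $H(t,X(t))=1$, since $\partial_x\ln H\ge\xi_-$.

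Conversely, suppose it holds. Then $m([-1,0])=0$. After a bounded change of $X$, we may assume $H(t,X(t))=1$. There is $x_0>0$ such that $\ln H(t,X(t)-x_0)\le-1$ for all $t$. Since $\ln H$ is convex in $x$, we get $\partial_x\ln H(t,X(t))\ge1/x_0$. With $0<\partial_t\ln H\le2$, this gives $|X'|\le2x_0$. For $t>0$,
\[
 1=H(t,X(t))\ge m((0,\varepsilon])\,e^{t-\varepsilon(|X(0)|+2x_0t)} .
\]
Letting $t\to\infty$ gives $m((0,\varepsilon])=0$ for $\varepsilon<1/(2x_0)$. Hence $\xi_->0$.

Now let $\xi_->0$ and $H(t,X(t))=1$. For fixed $c$, the quantity $t^{-1}\ln H(t,-ct)$ tends to the maximum of $1+\xi^2-c\xi$ over $\supp m$ as $t\to+\infty$, and to its minimum as $t\to-\infty$. These limits are positive for $c<c_\pm$ and negative for $c>c_\pm$, respectively. As $H$ increases in $x$, it follows that $-X(t)/t\to c_\pm$.

The trace of $u(t+\cdot,X(t)+\cdot)$ is the probability measure
\[
 e_\xi(t,X(t))\,dm(\xi)=\exp\bigl\{t\bigl[(\xi-\xi_\mp)(\xi-1/\xi_\mp)+o(1)\bigr]\bigr\}\,dm(\xi),\qquad t\to\pm\infty .
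\]
Its mass outside any neighborhood of $\xi_\mp$ tends to $0$, so it converges to $\delta_{\xi_\mp}$. Theorem~\ref{thm:main}(ii) gives local convergence of the profiles. The uniform limits at $x=\pm\infty$ and parabolic estimates upgrade it to $C^2(\R)$. Finally, a global mean speed $2$ forces $c_\pm=2$, so $m$ is a multiple of $\delta_1$.
\end{proof}

\end{document}
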